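\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\calclayout
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\md}{\operatorname{\mathsf{mod}}}
\newcommand{\Md}{\operatorname{\mathsf{Mod}}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
\newcommand{\Add}{\operatorname{\mathsf{Add}}}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\KG}{\mathsf{KG}}
\newcommand{\cok}{\operatorname{Coker}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\uh}{\underline{\mathsf{h}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
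\newcommand{\sI}{\mathsf{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sO}{\mathsf{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{s}[theorem]{}
\numberwithin{equation}{section}

\begin{document}

\title[Algebras with Krull-Gabriel dimension]
{Representation type of algebras with Krull-Gabriel dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16G60, 16G70, 16G50, 13C14, 03C60.}
\keywords{Krull-Gabriel dimension, Prest's conjecture, domestic algebras, generic modules, maximal Cohen-Macaulay modules, $\uh$-length.}

\begin{abstract}
Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. It is proved that if the Krull-Gabriel dimension of $\Lambda$ is finite, or merely defined as an ordinal, then $\Lambda$ is domestic. This settles one of the two implications of Prest's conjecture for all algebras. The proof is an argument of first Brauer-Thrall type for one-parameter families. Its main tool resembles the $\uh$-length, an invariant that Bahlekeh, Fotouhi and Salarian introduced for Cohen-Macaulay modules. Finally, we turn to orders over complete Cohen-Macaulay local rings and show that the stable category of maximal Cohen-Macaulay modules never has Krull-Gabriel dimension one. This removes the extra hypotheses from two theorems of Hiramatsu and Yoshino.
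\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A recurring aim in the representation theory of artin algebras is to read off the representation type from finiteness conditions on functors. The model is Auslander's theorem \cite{Au} that an artin algebra $\Lambda$ is of finite type exactly when all finitely presented functors on $\md\Lambda$ have finite length. The Krull-Gabriel dimension $\KG(\Lambda)$, introduced by Geigle \cite{Ge}, measures how far this condition fails. It is two for tame hereditary algebras and undefined for wild algebras. By theorems of Herzog \cite{He2} and Krause \cite{Kr1}, it is never one.

The main question about this invariant is \emph{Prest's conjecture}: a finite-dimensional algebra over an algebraically closed field has finite Krull-Gabriel dimension if and only if it is domestic; see \cite{Pr1,Pr2}. It has been verified class by class, for instance for hereditary algebras \cite{Ge}, string algebras \cite{Sc,LPP}, cycle-finite algebras \cite{Sk} and standard self-injective algebras of polynomial growth \cite{Pa}. Each of these proofs rests on a structure theory for the class in question. To our knowledge, neither implication was known in general.

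Parallel questions arise for maximal Cohen-Macaulay modules, where the first Brauer-Thrall conjecture fails if size is measured by multiplicity. Bahlekeh, Fotouhi and Salarian \cite{BFS} restored it by measuring a module by its \emph{$\uh$-length}, the length of a stable Hom module. A bound on $\uh$-length lets them pass to modules of finite length over a smaller ring, along a functor for which homomorphisms can be lifted up to a fixed error. Finiteness is then proved by arguments of finite length theory.

Our argument has a similar shape, with one-parameter families instead of single modules. For a module in such a family, we call $\uh$-length the dimension of its endomorphism ring modulo a suitable ideal that is stable under the Auslander-Reiten translation. The Kronecker algebra plays the role of the smaller ring. Our main result reads as follows; see Theorem \ref{main}.

\begin{theorem}\label{A}
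Let $\Lambda$ be a finite-dimensional algebra over an algebraically closed field. If $\KG(\Lambda)$ is defined, in particular if it is finite, then $\Lambda$ is domestic.
\end{theorem}

The converse implication of Prest's conjecture is not proved here.

Section 2 collects the results that we quote. In section 3 we obtain the bound on $\uh$-length; see Theorem \ref{bound}.

\begin{theorem}
If $\KG(\Lambda)$ is defined, then the members of the one-parameter families attached to the generic $\Lambda$-modules have $\uh$-length at most two.
\end{theorem}

Section 4 attaches to a generic module a functor to Kronecker modules and proves two lifting lemmas. Section 5 controls the values of this functor on the $\tau$-orbits of projective and injective modules. These results are combined in section 6.

The last section returns to the setting of \cite{BFS}. Let $\Lambda$ be an order and let $\md\underline{\CM}\Lambda$ be the category of finitely presented functors on the stable category of maximal Cohen-Macaulay modules. Hiramatsu and Yoshino \cite{HY} showed that a Gorenstein order for which this category has Krull-Gabriel dimension at most one is an isolated singularity. They also showed that dimension one does not occur for isolated singularities of uncountable $\CM$-type. We remove all of these restrictions; see Theorem \ref{order}.

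\begin{theorem}
For any order $\Lambda$ over a complete Cohen-Macaulay local ring, the Krull-Gabriel dimension of $\md\underline{\CM}\Lambda$ is different from one.
\end{theorem}

\section{Preliminary results}

This section fixes the notation, states the known results that we use, and defines $\uh$-length.

\begin{conv}
Until the end of section 6, $k$ is an algebraically closed field, $\Lambda$ is a finite-dimensional $k$-algebra, and $K=k(x)$. We write $D=\Hom_k(-,k)$, $\nu=D\Lambda\otimes_\Lambda-$ and $[Y,Z]=\dim_k\Hom(Y,Z)$. Unadorned tensor products are over $k$.
\end{conv}

\begin{s}\label{zg}
Let $\A$ be the abelian category of finitely presented covariant functors on $\md\Lambda$, extended to $\Md\Lambda$ by direct limits. Define Serre subcategories $\A_\alpha$ by letting $\A_\alpha$ consist of the objects that have finite length modulo $\A_{<\alpha}=\bigcup_{\beta<\alpha}\A_\beta$, where $\A_{<0}=0$. Then $\KG(\Lambda)$ is the least $\alpha$ with $\A=\A_\alpha$, and it is \emph{undefined} if there is none. The same definition applies to any small abelian category.

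The points of the Ziegler spectrum are the indecomposable pure-injective modules. For $F\in\A$, let $(F)$ be the set of points on which $F$ does not vanish. We use the following standard facts; see \cite{He1,Kr2,Pr2}.
\begin{enumerate}
\item[(Z1)] The spectrum is quasi-compact. The sets $(F)$ are its quasi-compact open sets, and they form a basis. Vanishing gives a bijection between closed sets and Serre subcategories of $\A$. Finite-dimensional points are open, and endofinite points are closed.
\item[(Z2)] If $\A/\mathcal S$ is a length category, then the points on which $\mathcal S$ vanishes are endofinite.
\item[(Z3)] Let $\KG(\Lambda)$ be defined. Then every non-empty closed set contains an endofinite point. For $F\neq0$, the set $(F)$ has points of maximal Cantor-Bendixson rank. They are finite in number, and for each such point $N$ the $\End(N)$-module $F(N)$ has finite length.
\item[(Z4)] The translation $\tau$ extends to an equivalence $\underline{\Md}\,\Lambda\to\overline{\Md}\,\Lambda$, which sends a module with projective presentation $p$ to $\Ker\nu p$. It preserves direct sums and satisfies $\tau D\cong D\tau^{-1}$. It induces a homeomorphism from the non-projective to the non-injective points, so it preserves the Cantor-Bendixson rank of infinite-dimensional points.
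\end{enumerate}
\end{s}

\begin{s}\label{tame}
If $\KG(\Lambda)$ is defined, then $\Lambda$ is not wild \cite{Kr2,Pr2}, so it is tame by Drozd's theorem \cite{CB1}. (We count finite type as tame and domestic.) A module is \emph{generic} if it is indecomposable, endofinite and infinite-dimensional. Its endomorphism ring is local with nilpotent radical. For tame $\Lambda$, Crawley-Boevey proved the following; see \cite[Theorem D]{CB1} and \cite[\S5]{CB2}.
\begin{enumerate}
\item[(T1)] In each dimension, all but finitely many indecomposable modules $M$ satisfy $\tau M\cong M$.
\item[(T2)] For each generic module $G$ there are a localization $\Gamma=k[x]_f$ and a $\Lambda$-$\Gamma$-bimodule $B_G$, free of finite rank over $\Gamma$, with $B_G\otimes_\Gamma K\cong G$. The functor $B_G\otimes_\Gamma-$ preserves indecomposability, non-isomorphism and almost split sequences.
\item[(T3)] $\Lambda$ is domestic if and only if it has only finitely many generic modules.
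\end{enumerate}
For $f(\lambda)\ne0$ put $G(\lambda)[n]=B_G/(x-\lambda)^nB_G$ and $G(\lambda)=G(\lambda)[1]$. Thus $G(\lambda)$ lies at the mouth of a homogeneous tube. Let $\HH$ be the set of all modules $G(\lambda)$, for all $G$. By specialization of matrix ranks, every $F\in\A$ satisfies
\begin{equation}\label{spec}
\dim_kF(G(\lambda))=\dim_KF(G)\quad\text{for almost all }\lambda.
\end{equation}
\end{s}

\begin{s}\label{stable}
An indecomposable module in $\md\Lambda$ is \emph{non-stable} if it is a summand of some $\tau^aD\Lambda$ or $\tau^{-a}\Lambda$ with $a\ge0$. Deleting these from the Auslander-Reiten quiver leaves the stable components. By \cite{HPR}, a stable component containing a $\tau$-periodic module is finite or is a tube $\mathbb ZA_\infty/\tau^n$.

If a periodic module has a non-stable neighbour, then some member of its $\tau$-orbit has a projective or injective neighbour. So only finitely many periodic modules have a non-stable neighbour. Every finite stable component contains such a module, since a finite component of the Auslander-Reiten quiver contains a projective \cite{ARS}. Hence the union $\X_0$ of the finite stable components is finite. Let $\X$ consist of $\X_0$ and the non-stable modules.
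\end{s}

\begin{dfn}
For $M,N\in\HH$, let $\uh(M,N)$ be $\Hom_\Lambda(M,N)$ modulo the maps that factor through $\add\X$. The \emph{$\uh$-length} of $M$ is $\dim_k\uh(M,M)$.
\end{dfn}

Let $\I_a$ and $\PP_a$ be the ideals of maps that factor through $\Add\bigoplus_{i<a}\tau^iD\Lambda$ and $\Add\bigoplus_{i<a}\tau^{-i}\Lambda$, respectively, where $i\geq 0$. By (Z4) and induction, $\tau^a$ induces equivalences
\begin{equation}\label{equiv}
\Md\Lambda/\PP_{a+b}\longrightarrow\Md\Lambda/(\I_a+\PP_b)\qquad(a,b\ge0).
\end{equation}

\begin{lemma}\label{oneside}
Let $M,N\in\HH$ and let $f:M\to N$ vanish in $\uh(M,N)$. Then $f$ factors through $\add(\X_0\cup\{\tau^aD\Lambda\}_{a\ge0})$, and also through $\add(\X_0\cup\{\tau^{-a}\Lambda\}_{a\ge0})$.
\end{lemma}
\begin{proof}
Let $\I$ and $\PP$ be the unions of the subspaces $\I_a(M,N)$ and $\PP_a(M,N)$. As $M$ and $N$ are $\tau$-invariant, \eqref{equiv} gives $\dim\PP=\dim(\I+\PP)=\dim\I$. Hence $\I=\PP$.
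\end{proof}

\section{Families of bounded $\mathsf h$-length}

The aim of this section is to bound the $\uh$-length on $\HH$. Throughout it, $\Lambda$ is tame.

\begin{s}
Let $M,N\in\HH$ and let $\xi:0\to M\to E\to N\to0$ be exact. Its defect is the functor $F_\xi=\cok(\Hom(E,-)\to\Hom(M,-))$, so that $F_\xi(Z)\cong\Hom(M,Z)\xi$ and
\begin{equation}\label{defect}
\dim F_\xi(Z)=[M\oplus N,Z]-[E,Z].
\end{equation}
Since $\tau N\cong N$, the Auslander-Reiten formula turns $\xi$ into a linear form on $\Hom(M,N)$. We have $F_\xi(Z)=0$ if and only if this form kills all maps that factor through $Z$. Therefore the space
\[
\E(N,M)=\{\xi\in\Ext^1(N,M)\mid F_\xi\text{ vanishes on }\X\}
\]
is dual to $\uh(M,N)$, and $\xi\ne0$ implies $F_\xi(M)\ne0\ne F_\xi(N)$. By Auslander's defect formula \cite{ARS}, a sequence in $\E(N,M)$ also stays exact under $\Hom(Z,-)$ for all $Z\in\X$.

Call the pair $(M,N)$ \emph{special} if $M\cong N$ or if some $\xi\in\E(N,M)$ has its middle term in $\add\X$. Otherwise call it \emph{ordinary}. If $E\in\add\X$, then $M\to E$ and $E\to N$ are $\add\X$-approximations, and they are minimal because $M,N\notin\X$. So each of $M,N$ determines the other. Thus every module belongs to only finitely many special pairs. A map $M\to N$ is \emph{ordinary} if the pair $(M,N)$ is.
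\end{s}

\begin{lemma}\label{periodic}
If $\xi\in\E(N,M)$, then every indecomposable summand of its middle term $E$ lies in $\X$ or in a tube of the stable quiver.
\end{lemma}
\begin{proof}
Since $F_\xi(\Lambda)=0$, the map $\nu M\to\nu E$ is injective. The horseshoe and snake lemmas give an exact sequence $\tau\xi:0\to\tau M\to\tau E\oplus J\to\tau N\to0$ with $J$ injective. Its defect vanishes on injective modules and, by (Z4), on $\tau Z$ for all $Z\in\X$. So $\tau\xi\in\E(N,M)$.

Iterating, we get $\dim\tau^nE\le\dim E$ for all $n\ge0$. By (T1), the $\tau$-orbit of a stable summand of $E$ cannot be infinite. Now apply \ref{stable}.
\end{proof}

Fix a tube of the stable quiver. For $F\in\A$, let $\varphi_F(r)$ be the sum of the numbers $\dim F(Z)$ over the modules $Z$ of quasi-length $r$ in the tube, and put $\varphi_F(0)=0$. The next lemma is a numerical form of Krause's construction of generic modules from tubes \cite{Kr1}.

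\begin{lemma}\label{slope}
If $F$ vanishes on all generic modules, then $\varphi_F$ is eventually constant.
\end{lemma}
\begin{proof}
If $0\to\tau Z\to Y\to Z\to0$ is almost split, then
\begin{equation}\label{mesh}
[U,\tau Z]-[U,Y]+[U,Z]=\text{the multiplicity of $Z$ as a summand of $U$}.
\end{equation}
For any $F'\in\A$, the function $\dim F'(-)$ is an alternating sum of three functions $[U,-]$. Far from the mouth, the tube has no non-stable neighbours. So \eqref{mesh} shows that $\varphi_{F'}$ is eventually linear, with an integer slope $\chi(F')\ge0$.

The function $\chi$ is additive on exact sequences and vanishes on simple functors. Hence $\mathcal S=\chi^{-1}(0)$ is a Serre subcategory containing $\A_0$, and $\A/\mathcal S$ is a length category. By (Z2), the corresponding closed set consists of generic modules. Thus $F\in\mathcal S$ by (Z1).
\end{proof}

\begin{prop}\label{factor}
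Let $M,N\in\HH$, and let $\mathcal J\subseteq\uh(M,N)$ be spanned by the composites of two ordinary maps. If $(M,N)$ is ordinary, then $\mathcal J=\uh(M,N)$. If $M=N$, then $\mathcal J$ has codimension at most two.
\end{prop}
\begin{proof}
Let $\mathcal J^\perp\subseteq\E(N,M)$ be the annihilator of $\mathcal J$, and let $0\ne\xi\in\mathcal J^\perp$ have middle term $E$. Then $F_\xi$ vanishes on all but finitely many members of $\HH$. By \eqref{spec} it vanishes on all generic modules.

Fix a tube and put $\varphi=\varphi_{F_\xi}$. Let $m_r$ and $e_r$ count the summands of $M\oplus N$ and of $E$ that have quasi-length $r$ in this tube. As $F_\xi$ vanishes on $\X$, formulas \eqref{defect} and \eqref{mesh} give
\[
2\varphi(r)-\varphi(r-1)-\varphi(r+1)=m_r-e_r .
\]
Sum over $r$ and use Lemma \ref{slope}. With $m=\sum m_r$ and $e=\sum e_r$, we obtain
\[
\varphi(1)=m-e.
\]
So $e=0$ for each tube that contains neither $M$ nor $N$. If $M\not\cong N$, then the tubes of $M$ and of $N$ have $m=1$ and $\varphi(1)\ge1$, so again $e=0$. By Lemma \ref{periodic}, $E\in\add\X$ and the pair is special. This proves the first claim.

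Let $M=N$. For the tube of $M$ we get $\dim F_\xi(M)=2-e$. Suppose that $e=0$ for some $\xi$. Then $E\in\add\X$, so every class in $\E(M,M)$ is a pushout of $\xi$. Hence $\E(M,M)=F_\xi(M)$ has dimension two. Otherwise each non-zero $\xi\in\mathcal J^\perp$ generates a one-dimensional $\End(M)$-module. Then $\mathcal J^\perp$ lies in the socle of $\Ext^1(M,M)$, which is one-dimensional.
\end{proof}

The following proof adapts the argument of Prest and Krause that the transfinite radical vanishes when the Krull-Gabriel dimension is defined; see \cite{Kr2,Pr2}.

\begin{theorem}\label{bound}
Let $\KG(\Lambda)$ be defined. Then $\uh(M,N)=0$ for every ordinary pair, and every module in $\HH$ has $\uh$-length at most two.
\end{theorem}
\begin{proof}
Let $\A'$ consist of the functors that vanish on $\X$, and let $\mathcal C\subseteq\A'$ consist of those that also kill all ordinary maps. Clearly $\mathcal C$ is closed under subquotients. It is closed under extensions by Proposition \ref{factor}.

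Suppose that $\mathcal C\ne\A'$. Choose $F\in\A'\setminus\mathcal C$ in $\A_\alpha$ with $\alpha$ minimal, and of minimal length modulo $\A_{<\alpha}$. Then for each subobject $F'\subseteq F$, one of $F'$ and $F/F'$ lies in $\mathcal C$. By Proposition \ref{factor}, there are ordinary maps $M_0\to M_1\xrightarrow{f}M_2\to M_3$ and an element $z_0\in F(M_0)$ whose successive images $z_1,z_2,z_3$ are non-zero.

The subfunctor $F'$ generated by $z_2$ is not in $\mathcal C$, so $F/F'\in\mathcal C$. Hence $z_1\in F'(M_1)$, that is, $z_1=F(gf)z_1$ for some $g:M_2\to M_1$. But $gf$ is nilpotent, because $M_1\not\cong M_2$. So $z_1=0$, a contradiction.

Thus, for an ordinary pair and $\xi\in\E(N,M)$, the functor $F_\xi$ kills every map $M\to N$. This says that $F_\xi(N)=0$, so $\xi=0$. The second assertion now follows from Proposition \ref{factor}.
\end{proof}

\section{Using Kronecker modules near a generic module}

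This section constructs the functor that replaces reduction modulo parameters, and shows that maps can be lifted along it up to a fixed error.

\begin{s}\label{kron}
A Kronecker module is a pair of linear maps $a,b:V_0\to V_1$. We regard a $k[x]$-module $V$ as the pair $x,1:V\to V$. The finite-dimensional indecomposables are the preprojectives $\sP_n$, the preinjectives $\sI_n$ and the regular modules $\sR_n(\lambda)$, $\lambda\in\mathbb P^1$. Here $[\sP_i,\sP_j]=[\sI_j,\sI_i]=\max(j-i+1,0)$. Put $\sR_n=\sR_n(0)=k[x]/(x^n)$, $\sQ=K$ and $\sO=k[[x]]$.

We need two facts from the classification of pure-injective Kronecker modules; see \cite{Ri,Pr2}. First, such a module $V$ is the pure-injective envelope of a direct sum $\bigoplus V_s$ of indecomposables. So $V$ is a summand of $\prod V_s$, and a finitely presented functor vanishes on $V$ if it vanishes on all $V_s$. Second, the indecomposable pure-injectives on which $a$ is not surjective are the $\sP_n$, the $\sR_n$ and $\sO$.
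\end{s}

\begin{s}
A \emph{pencil} is a pair of maps $a,b:P_1\to P_0$ between finitely generated projective $\Lambda$-modules. It defines an exact functor to Kronecker modules,
\[
\Psi Z=(\Hom(P_0,Z)\rightrightarrows\Hom(P_1,Z)),
\]
with a left adjoint $\Phi$ and a right adjoint $\Phi'$. All three functors are given by a finite-dimensional bimodule. So they preserve finite-dimensionality, products, direct limits and ultraproducts. Put $p=a-xb:P_1[x]\to P_0[x]$, $B=\cok p$ and $T=\cok p^*$, where $p^*$ is the transposed map of right modules. For a $k[x]$-module $V$ we have
\[
\Phi V=B\otimes_{k[x]}V,\qquad\Phi'V=\Hom_{k[x]}(T,V)=\Ker(\nu p\otimes_{k[x]}V).
\]
A map $f:\Phi V\to\Phi'V'$ yields $f^\flat:V\to\Psi\Phi V\to\Psi\Phi'V'\to V'$, naturally in $V$ and $V'$. We say that $V$ \emph{occurs in} $Z$ if it is a direct summand of $\Psi Z$.

Let $G$ be a generic $\Lambda$-module with a structure of finite-dimensional $\Lambda\otimes K$-module. The pencil is \emph{admissible} for $G$ if there are $K$-linear isomorphisms
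\[
\Psi G\cong\sQ\oplus(U\otimes K),\qquad\Phi\sQ\cong G\oplus(P\otimes K),\qquad\Phi'\sQ\cong G\oplus(J\otimes K),
\]
where $U,P,J$ are finite-dimensional over $k$, $P$ is projective and $J$ is injective.
\end{s}

\begin{lemma}\label{exist}
Let $\Lambda$ be tame and let $G$ be generic. There is an admissible pencil for $G$ such that, for all $\lambda\in k$ outside a finite set:
\begin{enumerate}
\item $\Phi\sR_1(\lambda)\cong G(\lambda)$, and $\Phi'\sR_1(\lambda)$ is the sum of $G(\lambda)$ and an injective module;
\item for all $Z\in\md\Lambda$ and all $n$, the multiplicity of $\sR_n(\lambda)$ in $\Psi Z$ equals that of $G(\lambda)[n]$ in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a finitely generated $\Lambda[x]$-submodule $B\subseteq B_G$ with $B_f=B_G$. After adding generators, $B$ has a presentation of degree at most one in $x$. This gives a pencil with $\Phi\sQ=G$ and $\Phi\sR_n(\lambda)=G(\lambda)[n]$ for $f(\lambda)\neq0$. Then (1) follows from $\tau G(\lambda)\cong G(\lambda)$. Assertion (2) follows from adjunction and the dual of \eqref{mesh}, applied in both categories.

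By (1), the module $\Phi'\sQ$ and a suitable module $G\oplus(J\otimes K)$ have isomorphic specializations at infinitely many $\lambda$. Their Hom space commutes with almost all specializations, so the determinant is a non-zero polynomial on it. Hence they are isomorphic.

Finally, bring $\Psi G$ to Kronecker normal form over $K$. By (2), for almost all $\mu$ the specialization $\Psi G(\mu)$ has exactly one eigenvalue outside a fixed finite subset of $\mathbb P^1$, namely $\mu$, and it is simple. So $\Psi G$ has $x$ as a simple eigenvalue, and its other eigenvalues are constant. All blocks other than $\sQ$ are therefore defined over $k$.
\end{proof}

\begin{s}\label{sym}
Admissibility is preserved when $(a,b)$ is changed by an element of $GL_2(k)$ and $K$ is reparametrized accordingly.

It is also self-dual. The transposed pencil satisfies $\Psi^{op}D\cong D\Psi$, and $K$-duality gives the three required isomorphisms for $G^*=\Hom_K(G,K)$. By elementary duality \cite{Pr2}, $G^*$ is a direct sum of copies of one generic module. There is just one copy, since $\sQ$ occurs in $G^*$ just once.
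\end{s}

\begin{s}\label{isog}
Until the end of section 5 we fix an admissible pencil for $G$. Let $\pi:\Psi G\to\sQ$ be the projection. Call a map \emph{small} if it factors through a direct sum of finite-dimensional modules, and write $\approx$ for equality modulo small maps. The functors $\Psi,\Phi,\Phi'$ preserve small maps.

No non-zero element of $\End(\sQ)=K$ is small. So taking the $\sQ$-component of $\Psi r$ defines a ring homomorphism $\End_\Lambda(G)\to K$, $r\mapsto\bar r$, and $r$ is invertible if and only if $\bar r\neq0$. The inclusion $\sQ\to\Psi G$ factors through the unit $\sQ\to\Psi\Phi\sQ$, and $\pi$ factors through the counit $\Psi\Phi'\sQ\to\sQ$. Hence this unit and this counit are isomorphisms modulo small maps. It follows that the map $G\to\Phi'\sQ$ adjoint to $\pi$ is a split monomorphism with injective cokernel.

Note that $\tau G\cong G$, and that $\tau B$ is represented by $L=\Phi'(k[x])$. Identify the summands $G$ of $B\otimes_{k[x]}K$ and $L\otimes_{k[x]}K$, and clear denominators. This gives $\Lambda[x]$-linear maps and a polynomial,
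\[
u:B\to L,\qquad w:L\to B,\qquad0\ne h\in k[x],
\]
such that $wu-h$ factors through $P[x]$ and $uw-h$ through $J[x]$. A polynomial that kills the torsion of $T$ induces a natural map $\Phi'V\to L\otimes_{k[x]}V$. Composing it with $w\otimes1$ gives a natural transformation
\[
j:\Phi'\longrightarrow\Phi
\]
on $k[x]$-modules, and $j_\sQ$ is an isomorphism modulo small maps. After rescaling $w$ and $h$, we have $j_{k[x]}=w$.
\end{s}

\begin{lemma}\label{lift1}
For each $c$ there is $n_0$ with the following property. If $n\ge n_0$, if $\gamma:\Phi\sR_n\to\Phi'\sR_n$ has $\gamma^\flat=1$, and if $0\ne g\in k[x]$ has degree at most two, then $x^c(\gamma\,\Phi(g)\,j\,\gamma)^\flat\ne0$.
\end{lemma}
\begin{proof}
Otherwise take a non-principal ultraproduct of counterexamples with $n\to\infty$. We obtain a $k[x]_{(x)}$-module $V$, a map $\gamma:\Phi V\to\Phi'V$ with $\gamma^\flat=1$, and an endomorphism $g$ of $V$ with $x^c(\gamma\Phi(g)j\gamma)^\flat=0$. Here $g$ is a power of $x$ times an automorphism. The elements $(x^{\lfloor n/2\rfloor-i})_n$, $i\in\mathbb Z$, define an embedding $e:\sQ\to V$.

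Let $\eta:\Phi\sQ\to\Phi'\sQ$ be adjoint to a retraction of the unit. It is an isomorphism modulo small maps. For any $e':\sQ\to V$ we have $\gamma\Phi(e')\approx\Phi'(e')\eta$, since the adjoints of both sides restrict to $e'$ along the unit. Using this twice, we get
\[
\gamma\Phi(g)j\gamma\Phi(e)\approx\gamma\Phi(ge)j_\sQ\eta\approx\Phi'(ge)\,\eta j_\sQ\eta .
\]
Since $(\eta j_\sQ\eta)^\flat$ is an automorphism of $\sQ$, the map $x^cge$ is small. But it is injective, and hence split, because $K$ is an injective $k[x]$-module. This is a contradiction.
\end{proof}

\begin{s}
For a Kronecker module $V$, put $X(V)=\Hom(k[x],V)$. For a $\Lambda$-module $Z$, put $X(Z)=\Hom_\Lambda(B,Z)=X(\Psi Z)$. These are $k[x]$-modules. An element $\alpha$ is \emph{$c$-null} if $x^c\alpha\in\bigcap_nx^nX$, and \emph{null} if it is $c$-null for some $c$. Let $\bar X$ be the quotient of $X$ by the null elements; it is torsion-free. Call $\alpha$ \emph{primitive} if its class is not in $x\bar X$.

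We have $X(\sP_n)=0$, $X(\sR_n)=\sR_n$ and $X(\sO)=\sO$, and $X(V)=xX(V)$ whenever $a$ is surjective on $V$. Hence for each finite-dimensional $Y$ there is $c$ such that all elements of $X(V)$, for $V\in\Add Y$, are $c$-null.

A pure-injective $\Lambda$-module $A$ is a \emph{test module} if $\sO$ occurs in $A$ and only finitely many $\sR_n$ occur in $A$.
\end{s}

\begin{lemma}\label{lift2}
Let $A$ be a test module. Then $\bar X(A)\ne0$ and $\bigcap_nx^n\bar X(A)=0$. Moreover, there are $c$ and $h_0\in k[x]$ such that:
\begin{enumerate}
\item every null element of $X(A)$ is $c$-null;
\item if $\alpha\in X(A)$ is primitive and $\alpha_Z:B\to Z$ factors through some $B/x^nB$, then there is $f:A\to Z$ such that $f\alpha h_0-\alpha_Zh$ is $c$-null.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Psi A$ as a summand of $\prod V_s$, as in \ref{kron}. Since $X$ commutes with products, all assertions except (2) can be checked on the factors. In the same way, a primitive $\alpha$ has a unit as its component in some factor $\sO$. By adjunction there is $v:A\to\Phi'\sO$ such that $(v\alpha)^\flat$ is the inclusion $k[x]\to\sO$.

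Let $N$ be the kernel of the counit $\Psi\Phi'\sO\to\sO$. By admissibility, $N$ is a $k[[x]]$-lattice in $U'\otimes k((x))$ for a finite-dimensional Kronecker module $U'$. So $N$ contains a direct sum of copies of $U'$ with finite codimension. This extension involves only finitely many of the copies. Hence $N\in\Add Y$ for a finite-dimensional $Y$, and after enlarging $c$ all elements of $X(N)$ are $c$-null.

Let $\gamma_0$ be the composite $B\xrightarrow{u}L\to\Phi'\sO$. Then $\gamma_0^\flat$ is multiplication by a polynomial $h_0$. So $v\alpha h_0-\gamma_0$ lies in $X(N)$ and is $c$-null. Also $j\gamma_0$ is $h$ times the canonical map $B\to\Phi\sO$. Extend $\alpha_Z$ to $\hat\alpha_Z:\Phi\sO\to Z$ and take $f=\hat\alpha_Zjv$.
\end{proof}

\section{Non-stable modules with large Kronecker summands}

A large summand of $\Psi M$ gives non-zero elements of $\uh$, unless the modules in $\X$ account for it. This section shows that they do not. We begin with preprojective summands.

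\begin{prop}\label{preproj}
Assume that $\sP_n$ occurs in a module $M\in\md\Lambda$ with $\tau M\cong M$, for arbitrarily large $n$. Then only finitely many $\sP_i$ occur in the modules $\tau^aD\Lambda$, $a\ge0$.
\end{prop}
\begin{proof}
{\sc Step 1.} Fix $c_0$ such that no $\sP_i$ with $i>c_0$ is a summand of $U\oplus\Psi D\Lambda$. For $Z\in\md\Lambda$ and $\phi:Z\to G$, put $\rho(\phi)=\pi\Psi(\phi)$. By \ref{isog}, every map $\Psi Z\to\sQ$ has the form $\rho(\phi)$, up to a map that factors through $\Add\Psi D\Lambda$.

Given a summand $\sP_i$ of $\Psi Z$ with $i>c_0$, let $\ell_Z(\phi)$ be the restriction of $\rho(\phi)$ to it. Regular and preinjective modules have no non-zero maps to $\sQ$. Therefore:
\begin{enumerate}
\item[(a)] $\ell_Z\ne0$, and $\ell_Z$ kills the maps through $\Add Y$ if $Y\in\md\Lambda$ and no $\sP_l$ with $l\ge i$ occurs in $Y$;
\item[(b)] $\ell_Z(r\phi)=\bar r\,\ell_Z(\phi)$ for $r\in\End_\Lambda(G)$.
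\end{enumerate}

The module $\sQ$ is a directed union of submodules of the form $\sP_m$. So we can fix an embedding $\epsilon:\sP_m\to\sQ$ such that each member $\phi$ of a chosen $K$-basis of $\Hom(D\Lambda,G)$, viewed as a map to $\Phi\sQ$, factors as $\Phi(\epsilon)\phi_0$. Let $e$ be the degree of a non-zero binary form that annihilates the regular part of $U$.

{\sc Step 2.} Suppose that some $\sP_i$ with $i>\max(c_0,m+e)$ occurs in $Z=\tau^aD\Lambda$, and take $a$ minimal. By (a), $\ell_Z$ kills $\I_a(Z,G)$. We use the equivalence \eqref{equiv} with $b=0$, identifying $\tau^aG$ with $G$. By (a) and (b), we have $\ell_Z(\tau^a\phi)\ne0$ for some basis element $\phi$.

Choose $M\cong\tau M$ such that the largest $\sP_n$ occurring in $M$ has $n>i$ and is larger than all those occurring in $\tau^{-l}\Lambda$ for $l<a$. Then $\ell_M$, defined by $\sP_n$, kills $\PP_a(M,G)$. The space $\Hom(M,G)$ is spanned by maps $\psi'$ such that, up to a map through $\Add\Psi D\Lambda$, the map $\rho(\psi')$ factors through a single $\sP_l$ with $l\le n$. So there is $\psi:M\to G$ such that $\ell_M(\psi)\ne0$ and $\tau^a\psi$ is represented by such a $\psi'$. Then
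\begin{equation}\label{upper}
\dim_k\ell_Z(\psi'\circ\Hom(Z,M))\le[\sP_i,\sP_l]\le n-i+1 .
\end{equation}

{\sc Step 3.} Let $\alpha:\Phi\sP_n\to M$ be adjoint to the inclusion. Let $W\subseteq\Hom(\sP_m,\sP_n)$ consist of the multiples of the binary form, so that $\dim W=n-m-e+1$. Take $0\neq v\in W$. The composite
\[
\sP_m\xrightarrow{v}\sP_n\to\Psi M\xrightarrow{\Psi\psi}\Psi G
\]
has non-zero $\sQ$-component. Its components in the preprojective and regular parts of $U\otimes K$ are zero. It extends along $\epsilon$, because $\sQ/\sP_m$ is a union of regular modules and so has no extensions by $\sQ$ or by the preinjective part of $U\otimes K$.

The extension is adjoint to a map $\Phi\sQ\to G$. Its restriction $r_v$ to $G$ has $\bar r_v\neq0$, so it is an automorphism. Put $f_v=\alpha\Phi(v)\phi_0:D\Lambda\to M$. Then $\psi f_v=r_v\phi$, and (b) gives
\[
\ell_Z(\psi'\circ\tau^af_v)=\overline{\tau^ar_v}\cdot\ell_Z(\tau^a\phi)\ne0 .
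\]
The left side is linear in $v$. So \eqref{upper} yields $n-m-e+1\le n-i+1$, contrary to $i>m+e$.
\end{proof}

Regular summands require a $\tau$-invariant test module. The Krull-Gabriel dimension supplies one.

\begin{s}\label{sigma}
Define $\sigma:X(Z)\to X(\tau Z)$ and $\sigma^-:X(\tau Z)\to X(Z)$ by $\sigma\alpha=\tau(\alpha)u$ and $\sigma^-\alpha=\tau^{-1}(\alpha w)$. Let $u^{op},w^{op}$ be the maps of \ref{isog} for the transposed pencil, rescaled to give the same $h$. Put
\[
u'=D\tau^{-1}(w^{op}):\tau DT\to DT,\qquad w'=D\tau^{-1}(u^{op}):DT\to\tau DT .
\]
Each congruence below involves a bounded number of applications of $\tau^{\pm1}$. So all of them hold modulo the maps through $\Add Y$, for one fixed $Y\in\md\Lambda$. We call these maps \emph{negligible} and write $\equiv$. Modulo negligible maps, $\sigma$ and $\sigma^-$ are well defined and $k[x]$-linear, $u'$ and $w'$ commute with $x$, and
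\[
\sigma^-\sigma\equiv h,\qquad w'u'\equiv h .
\]
Negligible elements of $X(Z)$ are $c$-null for a fixed $c$. Hence $\sigma$ and $\sigma^-$ induce $k[x]$-linear maps between $\bar X(Z)$ and $\bar X(\tau Z)$ with $\sigma^-\sigma=h$.
\end{s}

\begin{lemma}\label{test}
Let $\KG(\Lambda)$ be defined, and assume that infinitely many $\sR_n$ occur in finite-dimensional modules. Then there is a test module $A$ with $\tau A\cong A$.
\end{lemma}
\begin{proof}
The set $O_d=\{\sO\}\cup\{\sP_n,\sR_n\mid n>d\}$ is obtained from $(\cok a)$ by removing finitely many points that are open and closed. So $O_d=(F_d)$ for a finitely presented functor $F_d$. By \ref{kron}, a point $N$ lies in $(F_d\Psi)$ exactly when a member of $O_d$ occurs in $N$. These sets are non-empty and decrease with $d$. By (Z3), their points of maximal rank form one and the same finite set $\Omega$ for all large $d$.

Let $N\in\Omega$. For large $d$, the module $F_d(\Psi N)$ has finite length over $\End(N)$, and hence over $\End(\Psi N)$. Non-isomorphic summands of $\Psi N$ from $O_d$ give non-isomorphic composition factors. So only finitely many $\sP_n$ and $\sR_n$ occur in $N$. Since $N\in(F_d\Psi)$ for all $d$, the module $\sO$ occurs in $N$. Thus $N$ is a test module.

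By \ref{sigma}, $\bar X(\tau N)\ne0$. So \ref{kron} shows that $\sO$, or infinitely many $\sR_n$, occur in $\tau N$. Hence $\tau N\in(F_d\Psi)$ for all $d$, and $\tau N\in\Omega$ by (Z4). Therefore $\tau$ permutes $\Omega$, and $A=\bigoplus_{N\in\Omega}N$ is as required.
\end{proof}

\begin{s}\label{res}
Since $DT=\Phi'(Dk[x])$, each $f\in\Hom_\Lambda(B,DT)$ has a \emph{residue} $r(f)=f^\flat(1)\in Dk[x]$. It satisfies $r(xf)=r(fx)=xr(f)$. If $f$ factors through $Z\in\md\Lambda$, then only the summands $\sR_n(\lambda)$ of $\Psi Z$, $\lambda\in k$, contribute to $r(f)$. So $r(f)$ is torsion. Let $\ord f$ be the exponent of $x$ in a generator of its annihilator. The following properties are immediate.
\begin{enumerate}
\item[(a)] The maximum of $\ord f$, over all $f$ that factor through $Z$, is the largest $n$ such that $\sR_n$ occurs in $Z$, or $0$ if there is none.
\item[(b)] Let $f=\beta\alpha$ with $\alpha:B\to Z$ and $\beta:Z\to DT$. If $\alpha$ is $c$-null, or if the map $T\to DZ$ corresponding to $\beta$ is $c$-null, then $\ord f\le c$.
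\item[(c)] If $\ord f'<\ord f$, then $\ord(f+f')=\ord f$.
\end{enumerate}
\end{s}

\begin{lemma}\label{shift}
There are integers $c_0,c_1$ with the following property. Let $f$ and $f^+=u'\tau(f)u$ be maps $B\to DT$ that factor through finite-dimensional modules. If one of $\ord f$ and $\ord f^+$ exceeds $c_1$, then $\ord f^+=\ord f-c_0$.
\end{lemma}
\begin{proof}
We have $\Hom_\Lambda(B,DT)=DC$, where $C=T\otimes_\Lambda B$. This is a finitely generated $k[x,y]$-module, with $x$ acting on $T$ and $y$ on $B$. The class $t\in C$ of $b\in\Hom(P_1,P_0)$ satisfies $(x-y)t=0$, and $r(f)$ is the form $g\mapsto f(gt)$ on $k[x]$.

Now $C\otimes_{k[y]}k(y)$ is the cokernel of the matrix $a-xb$ of the Kronecker module $\Psi\Phi\sQ$ over $k(y)[x]$. By admissibility, the kernel $C_0$ of $x-y$ on $C$ has rank one over $k[y]$. The element $t$ is not torsion, since the unit $\sQ\to\Psi\Phi\sQ$ splits. So $r$ is surjective, and $qC_0\subseteq k[x]t$ for a polynomial $q\neq0$. We choose $q$ so that it also kills the residues of all negligible maps. If $r(f)=0$, then $qf$ vanishes on $C_0$, so $qf=xg-gx$ for some $g:B\to DT$.

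The map $f\mapsto q^2r(f^+)$ is well defined and $k[x]$-linear. It kills $\Ker r$, since $qf=xg-gx$ gives $qf^+\equiv xg^+-g^+x$. Hence
\[
q^2r(f^+)=\varepsilon(r(f))
\]
for an endomorphism $\varepsilon$ of $Dk[x]$. Likewise $q^2r(f^-)=\varepsilon'(r(f))$ for $f^-=\tau^{-1}(w'fw)$. From $(f^+)^-\equiv hfh$ we get $\varepsilon'\varepsilon=q^4h^2$. So $\varepsilon$ acts on the $x$-primary part $k((x))/k[[x]]$ of $Dk[x]$ as a non-zero power series. The lemma follows.
\end{proof}

\begin{prop}\label{regular}
Let $\KG(\Lambda)$ be defined. Then only finitely many $\sR_n$ occur in the modules $\tau^aD\Lambda$, $a\ge0$, or only finitely many occur in the modules $\tau^{-a}\Lambda$, $a\ge0$.
\end{prop}
\begin{proof}
Suppose that both statements fail.

{\sc Step 1.} Lemma \ref{test}, applied to the pencil and to its transpose, gives $\tau$-invariant test modules $A$ over $\Lambda$ and $A'$ over $\Lambda^{op}$. Identify $\tau A=A$ and $\tau^{-1}A'=A'$, so that $\tau DA'=DA'$. Then $\sigma$ is an injective endomorphism of $\bar X(A)$. In the same way, $\sigma'\alpha'=\tau^{-1}(\alpha'w^{op})$ defines an injective endomorphism of $\bar X(A')$. By Lemma \ref{lift2}, we can choose primitive $\alpha_n:B\to A$ and $\alpha'_n:T\to A'$, for $n\ge0$, with
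\[
\sigma\alpha_n=x^{e_n}\alpha_{n+1},\qquad\sigma'\alpha'_n=x^{e'_n}\alpha'_{n+1}
\]
modulo null elements. The integers $e_n,e'_n$ are bounded, because $\sigma$ and $\sigma'$ are invertible up to $h$.

Put $\beta_n=D\alpha'_n$. For $f:A\to DA'$ factoring through a finite-dimensional module, put $o_n(f)=\ord(\beta_nf\alpha_n)$. We have
\[
(\beta_nf\alpha_n)^+\equiv D(\sigma'\alpha'_n)\circ\tau f\circ\sigma\alpha_n .
\]
Set $\delta_n=\sum_{i<n}(e_i+e'_i-c_0)$. By Lemma \ref{lift2}(1), \ref{res} and Lemma \ref{shift}, there is a constant $c_2$ such that
\begin{equation}\label{track}
o_{n+1}(\tau f)-\delta_{n+1}=o_n(f)-\delta_n\quad\text{if }o_n(f)>c_2\text{ or }o_{n+1}(\tau f)>c_2 .
\end{equation}
Here $\tau f$ is any representative that factors through a finite-dimensional module. Enlarge $c_2$ so that $o_n(f)\le c_2$ whenever $f$ factors through $\add(\Lambda\oplus D\Lambda)$.

{\sc Step 2.} There is $c_3$ with the following property: if $\sR_l$ occurs in $Z\in\md\Lambda$ and $l>c_3$, then for each $n$ some $f:A\to Z\to DA'$ has $o_n(f)>c_2$.

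Indeed, the summand $\sR_l$ gives $\alpha_Z:B\to Z$ and $\beta_Z:Z\to DT$ with $\ord(\beta_Z\alpha_Z)=l$. Apply Lemma \ref{lift2}(2) to $\alpha_n,\alpha_Z$, and its transpose to $\alpha'_n,\beta_Z$. We obtain $f$ and fixed polynomials $h_0,h_0'$ such that $h'_0\beta_nf\alpha_nh_0$ and $h\beta_Z\alpha_Zh$ differ by a map of bounded order. This proves the claim.

{\sc Step 3.} Choose indecomposable modules $Z=\tau^{-i}P'$ and $Z'=\tau^{i'}J'$, with $P'$ projective and $J'$ injective, in each of which some $\sR_l$ with $l>c_3$ occurs. Let $s=\max(i,i')$, and let $\delta$ attain its minimum on $\{0,\dots,2s\}$ at $n$.

Suppose that $n\le s$. Take $f=g'g$ through $Z$ with $o_n(f)>c_2$, and put $f_m=\tau^m(g')\tau^m(g)$. By \eqref{track} and induction,
\[
o_{n+m}(f_m)=o_n(f)+\delta_{n+m}-\delta_n>c_2\qquad(0\le m\le i).
\]
But $f_i$ factors through $P'$, a contradiction. If $n>s$, start from a map through $Z'$ and apply $\tau^{-1}$ instead. After $i'$ steps we reach a map through $J'$ with $o_{n-i'}>c_2$, again a contradiction.
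\end{proof}

\section{Finiteness of the number of generic modules}

We can now prove the main result, stated in the introduction as Theorem \ref{A}.

\begin{theorem}\label{main}
If $\KG(\Lambda)$ is defined, then $\Lambda$ is domestic.
\end{theorem}
\begin{proof}
By \ref{tame}, $\Lambda$ is tame. Suppose that it has infinitely many generic modules. Consider the points each of whose neighbourhoods contains infinitely many generic modules. By (Z1), they form a non-empty closed set without finite-dimensional points. By (Z3), this set contains a generic module $G$. Take a pencil for $G$ as in Lemma \ref{exist}.

Let $\mathcal M$ consist of the modules in $\HH$ that are not isomorphic to any $G(\lambda)$. If $G'\not\cong G$ is generic, then some functor vanishes on $G$ but not on $G'$, since $G$ is a closed point. By \eqref{spec}, almost all $G'(\mu)$ lie in $\mathcal M$, and $G'$ lies in the closure of $\mathcal M$. Hence so does $G$.

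For a finite-dimensional Kronecker module $Y$, the points $N$ with $\Psi N\in\Add Y$ form a closed set, and it does not contain $G$. So infinitely many indecomposable Kronecker modules occur in members of $\mathcal M$. By Lemma \ref{exist}(2), the regular ones lie in finitely many tubes. This leaves three cases.

{\sc Case 1.} \emph{Infinitely many $\sP_n$ occur.} By Proposition \ref{preproj}, there is $M\in\mathcal M$ in which some $\sP_n$ occurs that is larger than all those occurring in $\X_0$ or in the modules $\tau^aD\Lambda$. Choose $\lambda$ as in Lemma \ref{exist} such that $(M,G(\lambda))$ is ordinary. A non-zero map $\Psi M\to\sP_n\to\sR_1(\lambda)$ is adjoint to a map $M\to\Phi'\sR_1(\lambda)$. By Theorem \ref{bound} and Lemmas \ref{oneside} and \ref{exist}(1), the latter factors through some $Y\in\add(\X_0\cup\{\tau^aD\Lambda\})$.

So a non-zero map $\sP_n\to\sR_1(\lambda)$ factors through $\Psi Y$. This requires a summand $\sP_l$ with $l\geq n$, or a summand $\sR_l(\lambda)$, of $\Psi Y$. The first is excluded by the choice of $n$ and the second by Lemma \ref{exist}(2).

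{\sc Case 2.} \emph{Infinitely many $\sI_n$ occur.} Apply Proposition \ref{preproj} to the transposed pencil. It shows that only finitely many $\sI_l$ occur in the modules $\tau^{-a}\Lambda$. Now argue dually to Case 1, using the map $G(\lambda)\to M$ adjoint to a non-zero map $\sR_1(\lambda)\to\sI_n\to\Psi M$.

{\sc Case 3.} \emph{Infinitely many modules of one tube occur.} By \ref{sym}, we may assume that these are modules $\sR_n$. Let $\sR_n$ be a summand of $\Psi M$, where $M\in\mathcal M$. Let $\alpha:\Phi\sR_n\to M$ and $\beta:M\to\Phi'\sR_n$ be adjoint to the inclusion and the projection. For $\theta\in\End(M)$, the map $(\beta\theta\alpha)^\flat$ is the $\sR_n$-component of $\Psi\theta$. By Lemma \ref{oneside} and Proposition \ref{regular}, there is $c$, independent of $M$ and $n$, such that
\[
x^c(\beta\theta\alpha)^\flat=0\quad\text{whenever $\theta$ vanishes in }\uh(M,M).
\]
By Theorem \ref{bound}, $M$ has $\uh$-length at most two. So $\theta=\alpha\Phi(g)j\beta$ vanishes in $\uh(M,M)$ for some non-zero polynomial $g$ of degree at most two. Then $\gamma=\beta\alpha$ satisfies $\gamma^\flat=1$ and $x^c(\gamma\Phi(g)j\gamma)^\flat=0$. For large $n$, this contradicts Lemma \ref{lift1}.

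Hence there are only finitely many generic modules, and (T3) completes the proof.
\end{proof}

Over a countable ring with undefined Krull-Gabriel dimension, the Ziegler spectrum has $2^{\aleph_0}$ points \cite{Zi,Pr2}. This gives the following consequence.

\begin{cor}
Every non-domestic finite-dimensional algebra over a countable algebraically closed field has $2^{\aleph_0}$ indecomposable pure-injective modules.
\end{cor}

\section{Krull-Gabriel dimension of $\CM$ modules over orders}

In this section the passage to a smaller ring is reduction modulo a faithful system of parameters, as in \cite{BFS}. We combine it with Herzog's observation \cite{He2} that functors have locally finite endomorphism rings modulo the functors of finite length.

\begin{conv}
Let $(R,\mathfrak m,k)$ be a complete Cohen-Macaulay local ring of dimension $d$, with arbitrary residue field. Let $\Lambda$ be an $R$-order, that is, a module-finite $R$-algebra which is maximal Cohen-Macaulay over $R$. The category $\CM\Lambda$ is contravariantly finite in $\md\Lambda$ \cite{AB}. So the finitely presented contravariant functors on it form an abelian category, which contains $\Hom_\Lambda(-,N)$ for all $N\in\md\Lambda$. The functors that vanish on $\Lambda$ form the Serre subcategory $\F=\md\underline{\CM}\Lambda$. The order $\Lambda$ is an \emph{isolated singularity} if $\underline{\End}(M)$ has finite length for all $M\in\CM\Lambda$.
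\end{conv}

The first lemma follows the method of Iyengar and Takahashi \cite{IT}.

\begin{lemma}\label{faithful}
If $\Lambda$ is an isolated singularity, then a power of $\mathfrak m$ annihilates $\Ext^1_\Lambda(M,-)$ for all $M\in\CM\Lambda$.
\end{lemma}
\begin{proof}
Call a class of modules \emph{uniform} if there are $n,t$ with $\mathfrak m^t\Ext^i_\Lambda(X,-)=0$ for all $X$ in the class and all $i\ge n$. Each class $\add X$, for $X\in\md\Lambda$, is uniform. Uniformity passes to summands, and from two terms of short exact sequences to the third.

We show by noetherian induction that $\md A$ is uniform for each quotient ring $A$ of $\Lambda$. If $A$ is not prime, its modules are extensions of modules over two fixed proper quotients. If $A$ is prime and artinian, then $\md A=\add A$. Otherwise, by the Cohen-Gabber theorem \cite{GO}, the centre of $A$ is finite and generically separable over a regular local subring $S$, of dimension $e\geq1$. So there is $0\ne s\in S$ such that multiplication by $s$ on $A$ factors through a free $S$-module, and also factors as a bimodule map through $A\otimes_SA\to A$.

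Let $X\in\md A$ and $Y=\Omega^e_AX$. Dimension shifting gives $s^e\Ext^1_S(Y,-)=0$. Hence multiplication by $s^{e+1}$ on $Y$ factors through a free $A$-module, and $Y$ is a summand of a first $A$-syzygy of $Y/s^{e+1}Y$. By induction, the modules $Y$ form a uniform class, and so do the modules $X$.

Finally, let $\omega=\Hom_R(\Lambda,\omega_R)$. Each $M\in\CM\Lambda$ embeds in some $\omega^a$ with cokernel in $\CM\Lambda$, and a power of $\mathfrak m$ kills $\Ext^{\geq1}_\Lambda(\omega,-)$. So on $\CM\Lambda$ we can lower $n$ to $1$.
\end{proof}

The next lemma is Maranda's argument in the form given by Yoshino \cite[Chapter 6]{Yo}.

\begin{lemma}\label{maranda}
Let $x_1,\dots,x_d$ be a system of parameters that annihilates $\Ext^1_\Lambda(M,-)$ for all $M\in\CM\Lambda$. Put $\bar M=M/(x_1^2,\dots,x_d^2)M$. Then $M\mapsto\bar M$ preserves indecomposability and non-isomorphism on $\CM\Lambda$.
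\end{lemma}
\begin{proof}
Let $x_i$ be regular on a module $N'$. Given a map $M\to N'/x_i^2N'$, the obstruction to lifting its reduction $M\to N'/x_iN'$ lies in $x_i\Ext^1(M,N')=0$. Apply this for $i=d,\dots,1$. It shows that every map $\bar M\to\bar N$ agrees modulo $(x_1,\dots,x_d)$ with a map $M\to N$. Both claims now follow from Nakayama's lemma and the fact that indecomposable modules have local endomorphism rings.
\end{proof}

An algebra is \emph{locally finite} if each finite subset lies in a subalgebra of finite length.

\begin{lemma}\label{locfin}
Let $A$ be an artin $R$-algebra. Let $\Gamma$ be a local $R$-algebra whose residue division ring $\Delta$ is a locally finite $k$-algebra. Suppose that $A$ and $\Gamma$ act on $N$ from the left and commute, and that $N$ has finite length over $\Gamma$. Then the $A$-module $N$ is a direct sum of copies of a module of finite length.
\end{lemma}
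\begin{proof}
We prove the following by induction on the Loewy length of $N$ over $\Gamma$. There are a finite-dimensional subalgebra $\Delta_0\subseteq\Delta$ and an $A$-submodule $W\subseteq N$ of finite length such that $N=\bigoplus\gamma_sW$ whenever the $\gamma_s\in\Gamma$ lift a right $\Delta_0$-basis of $\Delta$.

Let $N'$ be the last non-zero term of the radical series of $N$. It is a finite-dimensional $\Delta$-space; fix a basis. Take $\Delta_0$ and $W''$ for $N/N'$, and an $A$-submodule $\widetilde W\subseteq N$ of finite length that maps onto $W''$. Choose a finite-dimensional subalgebra $\Delta_1\supseteq\Delta_0$ containing the matrix entries of the action of $A$ on $N'$ and the coordinates of $\widetilde W\cap N'$. Let $W'$ be the $\Delta_1$-span of the basis.

Let $\epsilon_u\in\Gamma$ lift a right $\Delta_0$-basis of $\Delta_1$, and put $W=W'+\sum\epsilon_u\widetilde W$. The sum of the $\epsilon_uW''$ is direct, so $W\cap N'=W'$. If the $\gamma_s$ lift a right $\Delta_1$-basis of $\Delta$, then $N'=\bigoplus\gamma_sW'$ and $N/N'=\bigoplus\gamma_s\epsilon_uW''$. Hence $N=\bigoplus\gamma_sW$.
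\end{proof}

\begin{theorem}\label{order}
If $\md\underline{\CM}\Lambda$ has Krull-Gabriel dimension at most one, then $\Lambda$ is an isolated singularity of finite $\CM$-type. In particular, this dimension is never one.
\end{theorem}
\begin{proof}
{\sc Step 1.} Let $F\in\F$ and $y\in\mathfrak m$. By hypothesis, $F'/yF'$ has finite length for some $F'=y^nF$. By Nakayama's lemma, $F'(M)\ne0$ for only finitely many indecomposable $M$, and the simple functor at each such $M$ is finitely presented. So there is a right almost split epimorphism onto $M$, with a class $0\ne\xi\in\Ext^1(M,L)$.

The class $\xi$ is a pushout of each non-zero element of $\Ext^1(M,\Omega M)$. Since $\bigcap_ty^t\Ext^1(M,L)=0$, the element $y$ acts nilpotently on $\Ext^1(M,\Omega M)$, hence on $\underline{\End}(M)$ and on $F'(M)$. Thus a power of $y$ kills $F$. Taking $F=\underline{\Hom}(-,M')$ for arbitrary $M'\in\CM\Lambda$ shows that $\Lambda$ is an isolated singularity.

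{\sc Step 2.} Let $\G\supseteq\F$ consist of the finitely presented functors that are killed by a power of $\mathfrak m$. Its Hom modules have finite length. Its objects of finite length form a Serre subcategory $\G_0$; they are the functors that vanish on almost all indecomposables.

Endomorphism rings in $\G/\G_0$ are locally finite. Indeed, finitely many endomorphisms of $F$ are already defined modulo the subcategory $\G_\Sigma$ of functors supported on some finite set $\Sigma$ of indecomposables. The functor $F$ has a smallest subobject $F'$ with $F/F'\in\G_\Sigma$, and a largest subobject $F''\in\G_\Sigma$. So its endomorphism ring in $\G/\G_\Sigma$ is $\Hom(F',F/F'')$, which has finite length.

For a simple module $S$, the kernel of $\Hom(-,S)\to\underline{\Hom}(-,S)$ is supported on the projective cover of $S$. By the hypothesis and induction, $\Hom(-,N)$ therefore has finite length in $\G/\G_0$ for each $N$ of finite length.

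{\sc Step 3.} By Lemma \ref{faithful}, we can choose parameters as in Lemma \ref{maranda}. Put $A=\bar\Lambda$, and let $D$ denote Matlis duality. The functor $U:M\mapsto D\bar M=\Hom_\Lambda(M,DA)$ carries a right $A$-action. By Step 2 it lies in the category $\mathcal L$ of finite length objects of $\G/\G_0$.

Suppose that $\Lambda$ has infinite $\CM$-type, so that $U\ne0$ in $\mathcal L$. Let $E$ be the injective envelope of a composition factor of $U$ in the ind-completion of $\mathcal L$. Then $N=\Hom(U,E)$ is a non-zero $A$-module of finite length over the local ring $\End(E)$. The residue ring of $\End(E)$ is locally finite by Step 2. So Lemma \ref{locfin} gives an indecomposable summand $N_0$ of $N$ of finite length.

Let $N_0\to N_1$ be left almost split in $\md A$, and let $H$ be the kernel of $U\otimes_AN_0\to U\otimes_AN_1$ in $\G$. Since $\Hom(-,E)$ is exact,
\[
\Hom(H,E)=\cok(\Hom_A(N_1,N)\to\Hom_A(N_0,N))\ne0 .
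\]
So $H\notin\G_0$. On the other hand,
\[
DH(M)=\cok(\Hom_A(N_1,\bar M)\to\Hom_A(N_0,\bar M)),
\]
which is non-zero only if $N_0$ is a summand of $\bar M$. By Lemma \ref{maranda}, this happens for at most one indecomposable $M$. So $H\in\G_0$, a contradiction.

Thus $\Lambda$ has finite $\CM$-type, and every object of $\F$ has finite length.
\end{proof}

\end{document}
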